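\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Smaller weak $\frac1r$-nets for moving points,\\ with trajectories of the same degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rok and Smorodinsky proved that points moving in $\R^d$ along rational trajectories of bounded degree have a kinetic weak $\frac1r$-net of size $O(r^{d(d+1)/2}\log^d r)$.
(i) We reduce the size to $O(r^{d-1+\gamma})$ for $d\ge10$, and to $O(r^{d+\gamma})$ in lower dimensions, for every $\gamma>0$. The first bound is smaller than the best published bound for points that do not move.
(ii) For polynomial motion, each point of our net is a fixed convex combination of input points, so all its coordinates are polynomials of no larger degree than the input.
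(iii) If the trajectories have integer coefficients bounded by $\Delta$, the size drops to $r^{\lfloor d/2\rfloor+1}$ times a factor polylogarithmic in $r$ and $\Delta$. No general position is assumed.
\end{abstract}

\section{Introduction and Preliminaries}

The subject of this paper is the size and the complexity of weak $\frac1r$-nets for moving points. These nets were introduced by Rok and Smorodinsky \cite{RS}, following work of De Carufel et al.\ \cite{DC} on strong nets. We lower the exponent in their theorem from quadratic in the dimension to linear, and we show that the net can move as simply as the input does.

We begin with two standard facts. A \emph{trace} of a set system $(X,\mathcal R)$ on $Y\subset X$ is a set $R\cap Y$ with $R\in\mathcal R$. The system has \emph{growth} $v$ if every $m$-element subset has $O(m^v)$ traces. By the theorem of Haussler and Welzl \cite{HW}, if the growth is bounded, then for every finitely supported probability distribution on $X$ and every $0<\delta\le1$ there are $O(\frac1\delta\log\frac2\delta)$ points of the support that meet each range of probability at least $\delta$. Such a set is a \emph{strong $\delta$-net}. Second, $m$ polynomials of bounded degree in $v$ real variables have $O(m^v)$ sign patterns \cite[Section 6.2]{Mat}. In particular, intersections of boundedly many halfspaces have bounded growth.

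\subsection{Static weak $\frac1r$-nets}
A \emph{weak $\frac1r$-net} for an $n$-point set $P\subset\R^d$ is a set that meets every convex set containing more than $n/r$ points of $P$. Alon et al.\ \cite{ABFK} proved that its size can be bounded independently of $n$. Chazelle et al.\ \cite{CEG}, and later Matou\v sek and Wagner \cite{MW}, obtained the bound $r^d$ up to logarithmic factors. Rubin reduced the exponent to $\frac32+\gamma$ in the plane \cite{Ru1}, where He \cite{He} has removed the $\gamma$. Rubin \cite{Ru2} also improved the exponent in every higher dimension. For $d\ge5$ his exponent is $\frac12(d+\sqrt{d^2-2d})+\gamma$, which tends to $d-\frac12+\gamma$, and we know of no better published one. From below, Bhore, Browne and Zheng \cite{BBZ} recently showed that the exponent is at least $\sqrt{d/2}-O(1)$.

\subsection{Kinetic weak $\frac1r$-nets}
A \emph{moving point} $p$ in $\R^d$ has \emph{description complexity} $\beta$ if each coordinate of $p(t)$ is a quotient of polynomials of degree at most $\beta$ in the time $t$. The point is undefined when a denominator vanishes. It \emph{moves polynomially} if all denominators are $1$.

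\begin{definition}[\bf Kinetic Weak $\frac1r$-net]
Let $P$ be a set of $n$ moving points. A set $N$ of moving points is a kinetic weak $\frac1r$-net for $P$ if at each time $t\ge0$, every convex set that contains $p(t)$ for more than $n/r$ points $p\in P$ contains a point of $N(t)$.
\end{definition}

Under a general position assumption, Rok and Smorodinsky \cite{RS} constructed such nets of size $O(r^{d(d+1)/2}\log^dr)$ whose description complexity depends only on $d$ and $\beta$. For polynomial motion, one coordinate of each of their net points is a polynomial. One can also apply a static bound in the space of coefficient vectors, but then the exponent grows with $\beta$. Our main result is the following. Throughout, constants may depend on $d$, $\beta$ and $\gamma$.

\begin{theorem}[\bf Kinetic Weak $\frac1r$-net Theorem]\label{main}
Let $d\ge2$, $\gamma>0$ and $r\ge1$. Every finite set $P$ of moving points in $\R^d$ with description complexity $\beta$ has a kinetic weak $\frac1r$-net of description complexity $2d\beta$ and size
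\[
O(r^{d-1+\gamma})\quad\text{if }d\ge10,\qquad\qquad O(r^{d+\gamma})\quad\text{if }d\le9 .
\]
If $P$ moves polynomially, then each net point is a convex combination of at most $d$ points of $P$, with coefficients that do not depend on time. In particular, all its coordinates are polynomials of degree at most $\beta$.
\end{theorem}

The degree $\beta$ is optimal, since a finite net for a single moving point must contain that point.

\subsection{Trajectories with integer coefficients}
The main difficulty in Theorem~\ref{main} is that the coefficients of the trajectories may have arbitrarily many orders of magnitude. When they do not, the exponent can be halved.

\begin{theorem}[\bf Integer Trajectories]\label{integer}
Suppose in addition that all numerators and denominators have integer coefficients of absolute value at most $\Delta\ge2$, and put $k=\lfloor d/2\rfloor$. Then there is a net with the same properties of size
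$O\big(r^{k+1}\log^k\Delta\cdot\log(2r\log_2\Delta)\big)$.
\end{theorem}

We have not been able to prove the exponent $\lfloor d/2\rfloor+1$ for arbitrary coefficients, and neither theorem matches the lower bound of \cite{BBZ}.

Several ingredients come from earlier work. Lemma~\ref{ladder} is a positive-fraction form of P\'or's theorem on pseudo-geometric subsequences \cite{Por}, which grew out of \cite{BLN}. Reading convexity off the dominant coordinates of such a sequence is in the spirit of stair-convexity \cite{BMN}, and of the nets for the moment curve in \cite{MW,AKNSS}. Recursing on sets that are crowded in a small part of $P$ follows \cite{MW,Ru2}. Lemma~\ref{spread} is a standard chaining argument. Lemma~\ref{levels} uses the pigeonhole argument of Siegel's lemma; see \cite{GPS} for the doubly exponential ratios that point configurations can force.

\section{Ladders and the Bound for Integer Trajectories}

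Let $V=\R^M$ be the space of $(d+1)$-tuples $x=(x_0,\dots,x_d)$ of polynomials of degree at most $2d\beta$. We identify a moving point $p$ with $(D^2,D^2p)\in V$, where $D$ is the product of its denominators. Conversely, a positive combination $x$ of points of $P$ represents the moving point $(x_1/x_0,\dots,x_d/x_0)$. This has description complexity $2d\beta$, and for polynomial motion it is a fixed convex combination.

A \emph{snapshot} is a pair $(S,t)$ with $\emptyset\ne S\subset P$ and all points of $S$ defined at $t$. A vector $x\in V$ \emph{hits} it if $x(t)\in\R^{d+1}$ is a nonzero vector in the cone generated by $S(t)$. So our task is to hit all snapshots with $|S|>n/r$ by positive combinations of at most $d$ points of $P$. If $|Y|=O(1)$, the vectors that hit $(Y,t)$ form an intersection of $O(1)$ halfspaces of $V$. The strong net theorem therefore gives:

\begin{lemma}\label{round}
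Let $x$ be a random vector of $V$ with finitely many values. Some $O(\frac1\delta\log\frac2\delta)$ of these values hit every snapshot $(S,t)$ for which there is $Y\subset S$ of size $O(1)$ such that $x$ hits $(Y,t)$ with probability at least $\delta$.
\end{lemma}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$ and $\beta$, and $A\asymp B$ if $A\lesssim B\lesssim A$. We write $A\ll B$ if $A\lesssim K^{-1/4}B$. Here $K$ is a constant that is large compared with $M$ and with the finitely many $C$ that occur. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $K$. All functionals are linear.

\begin{definition}[\bf Ladder]
A ladder consists of a subspace $E\subset V$, a basis $\varphi_0,\dots,\varphi_e$ of $E^*$, and nonempty sets $Z_1,\dots,Z_\ell\subset E$, called \emph{rungs}. Each rung is defined by the conditions $\varphi_k>0$ together with lower and upper bounds on the ratios $\varphi_{k+1}/\varphi_k$. Each of these ratios grows by a factor at least $K$ from any point of a rung to any point of a later rung.
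\end{definition}

\begin{lemma}\label{ladder}
For every $\ell$ there is $c>0$ such that every nonempty finite $S\subset V\setminus\{0\}$ has a ladder with $\ell$ rungs, each containing at least $c|S|$ points of $S$.
\end{lemma}
\begin{proof}
Consider a long sequence of nonzero vectors. By Ramsey's theorem we may pass to a long subsequence in which the rank of a tuple of at most $M+1$ terms depends only on its size. Then for some $e\ge0$, any $e+1$ terms are a basis of the same space $E$. We may also assume that a determinant function $[\,\cdot\,]$ on $E$ is positive on all increasing $(e+1)$-tuples.

For $0\le k<e$ and an increasing $(e+3)$-tuple $(A,u,y,y',u',B)$ with $|A|=k$, put
\[
\chi=\frac{[A,u,y',B]\,[A,y,u',B]}{[A,u,y,B]\,[A,y',u',B]} .
\]
By Ramsey's theorem again, assume for each $k$ that either always $\chi\ge2$ or always $\chi<2$. The latter is impossible. Indeed, fix $A$, $B$ and five terms between them. Modulo $A$ and $B$, and after positive scaling, these terms have coordinates $(1,\theta_1),\dots,(1,\theta_5)$ with positive gaps $g_i=\theta_{i+1}-\theta_i$. The first four give $\chi=1+(\theta_4-\theta_1)g_2/(g_1g_3)\ge1+g_2/g_3$, and the last four give $\chi\ge1+g_3/g_2$.

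Let $u_1,\dots,u_e$ be the first terms and $u'_1,\dots,u'_e$ the last ones, and put
$\varphi_k(x)=[u_1,\dots,u_k,x,u'_{k+1},\dots,u'_e]$.
These functionals are positive on the terms in between, and $\varphi_{k+1}/\varphi_k$ grows by a factor $\chi\ge2$ from one such term to the next. Thinning out, we get terms $y_0,\dots,y_{2\ell}$ along which it grows by a factor $K$. The $\varphi_k$ form a basis, being triangular on $u_1,\dots,u_e,y_0$.

Now draw a sequence of sufficient constant length independently and uniformly from $S$. For some $e$, such a subsequence appears in some fixed positions with probability at least a constant $c$. Fix the $u_i$, the $u'_i$ and the $y_{2i}$ so that the conditional probability is still at least $c$. Let $Z_i$ consist of the $x\in E$ with all $\varphi_k(x)>0$ whose ratios are at least $K$ times those of $y_{2i-2}$ and at most $1/K$ times those of $y_{2i}$. Then $y_{2i-1}\in Z_i$ with probability at least $c$.
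\end{proof}

Let $f=\sum c_k\varphi_k\neq0$. We say that $\varphi_k$ \emph{rules} $f$ on a rung if $|c_k|\varphi_k\ge K|c_l|\varphi_l$ there for all $l\ne k$. Then $f$ has the sign of $c_k$ and is within a factor $2$ of $c_k\varphi_k$. The quotient of a later nonzero term of $f$ by an earlier one is, in absolute value, at most $1/K$ on an initial segment of rungs and at least $K$ on a final segment, with at most two rungs in between. Hence $f$ has a ruling term on all but at most $M^2$ rungs, and the ruling index never decreases along the ladder. If one term rules on two rungs, it rules on all rungs between them.

A ladder is \emph{adapted} to a subspace $U\subset E^*$ if there are a set $I$ of indices and a basis $(f_k)_{k\in I}$ of $U$ with the following property: the coefficient of $\varphi_l$ in $f_k$ is $1$ for $l=k$ and $0$ for the other $l\in I$, and $\varphi_k$ rules $f_k$ on every rung. We call the $\varphi_k$ with $k\in I$ the \emph{pivots} of $U$.

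\begin{lemma}\label{pivot}
Given $\ell$ and $U$, every ladder of sufficiently large constant length has $\ell$ consecutive rungs that are adapted to $U$. In an adapted ladder, a term that rules a member of $U$ on some rung is a pivot.
\end{lemma}
\begin{proof}
Write a basis of $U$ as the rows of a matrix, and let $\det_I$ be its maximal minor with column set $I$. Each $I$ with $\det_I\neq0$ determines a basis $(f_{I,k})_{k\in I}$ with the required coefficients. These are boundedly many functionals, so on some $\ell$ consecutive rungs each of them is ruled by a single term. Take $y$ in one of these rungs and choose $I$ maximizing $|\det_I|\prod_{k\in I}\varphi_k(y)$. By Cramer's rule no term of $f_{I,k}$ exceeds $\varphi_k$ in absolute value at $y$, so $\varphi_k$ is the ruling term.

If $\varphi_l$ with $l\notin I$ ruled $f=\sum c_k\varphi_k\in U$, then $f=\sum_{k\in I}c_kf_k$ would give $|f|\le 2M|c_l|\varphi_l/K$, which contradicts $|f|\ge|c_l|\varphi_l/2$.
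\end{proof}

A functional $g$ \emph{tracks} $\varphi_k$ on a set if $|g|\asymp c\varphi_k$ there for some $c>0$. For $Q\subset P$, a \emph{$Q$-minor} is a functional $x\mapsto\det(x,q_1,\dots,q_i)$, where $i\ge0$, the $q$'s belong to $Q$, and the determinant is taken in some $i+1$ of the standard coordinates of $V$. Let $W_t\subset E^*$ be the span of the functionals $x_0(t),\dots,x_d(t)$.

\begin{lemma}\label{frame}
For every constant $\ell$ there is $Q\subset P$ of size $m=O(r\log2r)$ such that each snapshot $(S,t)$ with $|S|>n/r$ has a ladder of length $\ell$ with the following properties. Each rung contains $\Omega(|S|)$ points of $S$ and a point of $Q$. Each $\varphi_k$ is tracked on the union of the rungs by a $Q$-minor. The ladder is adapted to $W_t$.
\end{lemma}
\begin{proof}
Take a longer ladder from Lemma~\ref{ladder}, and let $Q$ be a strong $\frac cr$-net for $P$ with respect to all possible rungs. Choose points $u_i\in Q$ from the first $e$ rungs and $u'_i\in Q$ from the last $e$, and discard those rungs. For $x$ in a remaining rung, expand the determinant of $u_1,\dots,u_k,x,u'_{k+1},\dots,u'_e$ in the coordinates $\varphi_0,\dots,\varphi_e$. Undoing an inversion increases a term by a factor at least $K$, so the diagonal term dominates. Thus this determinant tracks $\varphi_k$, and on $E$ it is a multiple of a $Q$-minor. Now apply Lemma~\ref{pivot}.
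\end{proof}

Fix a snapshot and such a ladder, with $\ell=12d+11$. Let $\omega_0,\dots,\omega_h$ be the pivots of $W_t$ in their order, so $0\le h\le d$, and let $f_0,\dots,f_h$ be the corresponding basis. For $x\in E$ the numbers $f_k(x)$ determine $x(t)$. On the rungs we have $f_k\asymp\omega_k$, and each ratio
\[
\rho_k=\omega_{k+1}/\omega_k
\]
grows by a factor $K$ from rung to rung. Fix sets $S_a\subset S\cap Z_a$ of size $\Omega(|S|)$ and points $z_a\in S_a$.

Let $x=\sum\lambda_ip_i$ be a positive combination of at most $d$ points from the rungs, its \emph{summands}. A summand \emph{leads} at $k$ if $\lambda_i\omega_k(p_i)\gtrsim\omega_k(x)$; the largest contribution always does. If $p$ leads at $k$, then
\begin{equation}\label{lead}
\rho_{k-1}(x)\lesssim\rho_{k-1}(p),\qquad \rho_k(p)\lesssim\rho_k(x).
\end{equation}
We say that $z_a$ \emph{serves} the index $k$ for $x$ if $\rho_{k-1}(x)\ll\rho_{k-1}(z_a)$ and $\rho_k(z_a)\ll\rho_k(x)$. Conditions involving $\rho_{-1}$ or $\rho_h$ are omitted.

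\begin{lemma}\label{hit}
If each of $0,\dots,h$ is served for $x$, then every $v\in E$ with $f_k(v)\asymp\omega_k(x)$ for all $k$ hits $(\{z_1,\dots,z_\ell\},t)$.
\end{lemma}
\begin{proof}
Let $y_k$ serve $k$. Since $\rho_k(y_k)\ll\rho_k(y_{k+1})$, these points appear in the order of the rungs. For $i>k$,
\[
\frac{f_i(y_k)/f_i(v)}{f_k(y_k)/f_k(v)}\asymp\prod_{k\le l<i}\frac{\rho_l(y_k)}{\rho_l(x)}\le\prod_{k\le l<i}\frac{\rho_l(y_l)}{\rho_l(x)}\ll1,
\]
and symmetrically for $i<k$. After scaling its columns, the matrix $(f_i(y_k)/f_i(v))$ is therefore close to the identity, and its inverse maps the all-ones vector to a positive vector. Hence $v(t)$ is a positive combination of the $y_k(t)$.
\end{proof}

A \emph{scheme} is a sequence of $j-1<d$ pairs of indices $(\kappa_i,\kappa'_i)$, called \emph{links}, with $\kappa_i\le\kappa'_i\le\kappa_{i+1}$. A \emph{chain} for it is a positive combination $x=\sum_{i=1}^j\lambda_ip_i$ with $p_i\in S_{12i}$ such that, writing $\sigma_i=\omega_{\kappa'_i}/\omega_{\kappa_i}$,
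\begin{equation}\label{chain}
\min_{S_{12i+5}}\sigma_i\ \lesssim\ T_i:=\frac{\lambda_{i+1}\,\omega_{\kappa'_i}(p_{i+1})}{\lambda_i\,\omega_{\kappa_i}(p_i)}\ \lesssim\ \max_{S_{12i+5}}\sigma_i\qquad(1\le i<j).
\end{equation}
In particular $\sigma_i(p_i)\lesssim T_i\lesssim\sigma_i(p_{i+1})$. By the monotonicity of the ratios, this yields
\begin{equation}\label{dom}
\lambda_{i+1}\omega_l(p_{i+1})\lesssim\lambda_i\omega_l(p_i)\quad(l\le\kappa_i),\qquad
\lambda_i\omega_l(p_i)\lesssim\lambda_{i+1}\omega_l(p_{i+1})\quad(l\ge\kappa'_i).
\end{equation}
So in a chain, $p_i$ leads at $\kappa_i$ and $p_{i+1}$ leads at $\kappa'_i$.

\begin{lemma}\label{serve}
Let $x$ be a combination as above with no summand in the first or last rung.
\begin{itemize}
\item[(a)] The indices $0$ and $h$ are served.
\item[(b)] If no summand lies in $Z_a,\dots,Z_{a'}$ and $\rho_k(z_a)\ll\rho_k(x)\ll\rho_k(z_{a'})$, then $k$ and $k+1$ are served.
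\item[(c)] Let $p_i\in S_{12i}$ and $p_{i+1}\in S_{12i+12}$ be summands with none between them. Suppose that they satisfy \eqref{chain} for a link $(\kappa,\kappa')$ and lead at $\kappa$ and $\kappa'$, respectively. If $\kappa'\le\kappa+1$, then $\kappa$ and $\kappa'$ are served. If $\kappa'=\kappa+2$, then $\kappa+1$ is served.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By \eqref{lead}, the points chosen in the first and last rungs serve $0$ and $h$.

(b) By \eqref{lead}, a summand $p$ leading at $k$ precedes $z_{a'}$, and hence $z_a$. Thus $\rho_{k-1}(x)\lesssim\rho_{k-1}(p)\ll\rho_{k-1}(z_a)$, and $z_a$ serves $k$. Symmetrically, $z_{a'}$ serves $k+1$.

(c) Put $z=z_{12i+4}$ and $z'=z_{12i+6}$. If $\kappa'=\kappa$, both summands lead at $\kappa$, and $z$ serves $\kappa$ by \eqref{lead}. Otherwise $\sigma_i(x)\asymp T_i$, so $\sigma_i(z)\ll\sigma_i(x)\ll\sigma_i(z')$. If $\kappa'=\kappa+1$, apply (b). If $\kappa'=\kappa+2$, put $k=\kappa+1$, so that $\sigma_i=\rho_{k-1}\rho_k$. If a summand leading at $k$ precedes $z$, then $\rho_{k-1}(x)\ll\rho_{k-1}(z)$, hence $\rho_k(z)\ll\rho_k(x)$, and $z$ serves $k$. Otherwise it follows $z'$, and symmetrically $z'$ serves $k$.
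\end{proof}

To \emph{pair up} an interval of indices means to split it into consecutive pairs $\{k,k+1\}$ and at most one singleton $\{k\}$, and to take the corresponding links $(k,k+1)$ and $(k,k)$.

\begin{proof}[Proof of Theorem~\ref{integer}]
Choose uniformly $j\le\lfloor d/2\rfloor+1$ and $p_1,\dots,p_j\in P$. Put $\lambda_1=1$, and let each $\lambda_{i+1}/\lambda_i$ be a uniformly random power of $2$ between $\Delta^{-C}$ and $\Delta^C$, for a large constant $C$. Let $x=\sum\lambda_ip_i$.

For a snapshot with $|S|>n/r$, take the scheme obtained by pairing up $\{1,\dots,h-1\}$. It has $\lfloor h/2\rfloor$ links. With probability $\Omega(r^{-j})$, the number $j$ fits this scheme and $p_i\in S_{12i}$ for all $i$. Condition \eqref{chain} then holds whenever, with $z=z_{12i+5}$,
\[
\frac{\lambda_{i+1}}{\lambda_i}\asymp\frac{\omega_{\kappa'_i}(z)}{\omega_{\kappa'_i}(p_{i+1})}\cdot\frac{\omega_{\kappa_i}(p_i)}{\omega_{\kappa_i}(z)} .
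\]
Each $\omega_k$ is tracked by a $Q$-minor, whose values on the sets $S_a$ are nonzero integers of absolute value $\Delta^{O(1)}$. So the right-hand side lies between $\Delta^{-C}$ and $\Delta^C$, and $x$ is a chain with probability $\Omega(r^{-j}\log^{1-j}\Delta)$. By Lemmas~\ref{serve} and~\ref{hit}, a chain hits $(\{z_1,\dots,z_\ell\},t)$. Lemma~\ref{round} completes the proof.
\end{proof}

\section{Weak $\frac1r$-nets for Arbitrary Trajectories}

We first describe the plan. To build a chain we need ratios such as $\omega_k(p)/\omega_k(p')$, and now there are too many possibilities to try them all. We show that either $S$ is crowded in one of a few small subsets of $P$, and we can recurse, or all but $b$ of the $\omega_k$ are tracked by functionals from a list of constant size. The recursion has exponent $d+1-b$. Isolated untracked indices do no harm, which gives the exponent $d$. To reach $d-1$ we must handle two adjacent untracked indices. For these we add one more summand and guess its weight. The guess is affordable because the logarithms of the determinants formed from $m$ points have only $O(m)$ orders of magnitude.

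Put $b=2$ if $d\ge10$ and $b=1$ otherwise. Let $s=d+1-b\ge2$ and $\alpha=s+\gamma$. A \emph{test family} is a finite list $\mathcal A$ of sets $A\subset P$ with weights $0<w_A\le1$. Its \emph{cost} is $\sum_A\big(|A|/(w_An)\big)^\alpha$. A set $S$ is \emph{spread} if $|S\cap A|\le w_A|S|$ for all $A\in\mathcal A$. The proofs of the next two lemmas are given at the end of the section.

\begin{lemma}\label{track}
There are a test family of cost at most $\frac12$, a set $\mathcal G$ of $O(1)$ functionals on $V$, a set $\Theta$ of $O(1)$ real numbers, and $Q\subset P$ of size $m=O(r\log2r)$ with the following property. Every snapshot with $|S|>n/r$ and $S$ spread has a ladder of length $12d+11$ as in Lemma~\ref{frame}, and sets $S_a\subset S\cap Z_a$ of size $\Omega(|S|)$, such that:
\begin{itemize}
\item[(a)] all but at most $b$ of $\omega_0,\dots,\omega_h$ are tracked on $\bigcup S_a$ by members of $\mathcal G$;
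\item[(b)] if $g,g'\in\mathcal G$ and $g$ has no zero on $S_a$, then some $\theta\in\Theta$ lies between the minimum and the maximum of $|g'/g|$ on $S_a$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{guess}
Let $|Q|=m$. There are a partition of $[\frac12\log K,\infty)$ into $O(m)$ intervals and, for each $q\in P$, a set $\Gamma(q)$ of $O(m)$ real numbers with the following property. Let $f,f'$ be $Q$-minors, let $z\in Q$, and suppose that
\[
X=\log\left|\frac{f(q)f'(z)}{f'(q)f(z)}\right|
\]
is defined and lies in an interval of the partition with left endpoint $L$. Then $0\le X-\xi\le L/2$ for some $\xi\in\Gamma(q)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
We will show that $C_1r^\alpha$ vectors hit all snapshots with $|S|>n/r$ and $S$ spread. This implies the bound $2C_1r^\alpha$ for all snapshots with $|S|>n/r$, by induction on $n$. Indeed, if $S$ is not spread, then for some $A\in\mathcal A$ we have $|S\cap A|>|A|/r_A$, where $r_A=r|A|/(w_An)$. Necessarily $r_A>1$, and $|A|<n$ by the bound on the cost. So it suffices to add a net for $A$ with parameter $r_A$ whenever $r_A>1$. These nets have total size at most $2C_1\sum r_A^\alpha\le C_1r^\alpha$.

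Define a random vector as follows, all choices being uniform. Choose $j\le d$, points $p_1,\dots,p_j\in P$, and for each $i<j$ functionals $g_i,g'_i\in\mathcal G$ and a number $\theta_i\in\Theta$. Put
\[
\lambda_1=1,\qquad\lambda_{i+1}=\theta_i\lambda_i\left|\frac{g_i(p_i)}{g'_i(p_{i+1})}\right|,\qquad x^0=\sum_{i=1}^j\lambda_ip_i .
\]
With probability $\frac12$, and always if $j=d$, output $x^0$. Otherwise choose $i\le j$, $g\in\mathcal G$, $q\in P$ and $\xi\in\Gamma(q)$, and output
\[
x^0+\lambda q,\qquad\text{where }\lambda=\lambda_i\left|\frac{g(p_i)}{g(q)}\right|\exp(-\xi).
\]
If a weight is undefined or not positive, output $p_1$.

Fix a snapshot with $|S|>n/r$ and $S$ spread. By Lemma~\ref{round}, it suffices to find $Y\subset S$ of size $O(1)$ such that $(Y,t)$ is hit with probability $\Omega(r^{-s}\log^{-2}2r)$. Take the ladder of Lemma~\ref{track}, and call an index $k$ \emph{hidden} if no member of $\mathcal G$ tracks $\omega_k$. Suppose that a scheme with $j-1$ links uses no hidden index. Let $g_i$ and $g'_i$ track $\omega_{\kappa_i}$ and $\omega_{\kappa'_i}$, and let $\theta_i$ be given by Lemma~\ref{track}(b) for $S_{12i+5}$. Then \eqref{chain} holds whenever $p_i\in S_{12i}$ for all $i$. Hence $x^0$ is a chain for this scheme with probability $\Omega(r^{-j})$.

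\medskip\noindent{\bf Case 1: $h\le1$, or no two hidden indices are adjacent.}
Take the link $(k-1,k+1)$ for each hidden $k\in\{1,\dots,h-1\}$, and pair up the remaining intervals of $\{1,\dots,h-1\}$. This gives a scheme with $j\le\max(h,1)\le d$. When $b=2$ there are at most three such intervals, so $j\le d/2+3\le d-1$. Thus $j\le s$ for both values of $b$. By Lemmas~\ref{serve} and~\ref{hit}, every chain hits $(\{z_1,\dots,z_\ell\},t)$.

\medskip\noindent{\bf Case 2: $h\ge2$, and the hidden indices are $k$ and $k+1$.}
Here $b=2$ and $d\ge10$. Reversing both the order of the rungs and the order of the indices preserves all our assumptions, so we may assume that $k\ge1$. Pair up the at most two intervals of $\{1,\dots,h-1\}\setminus\{k,k+1\}$. If $k+1<h$, add the link $(k-1,k+2)$, and say it is the $i$-th link. If $k+1=h$, put $i=j$ and ignore all statements about $p_{i+1}$, $T_i$ and indices above $h$. In both cases $j\le(d+3)/2$, and since $j$ is an integer and $d\ge10$,
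\[
j+3\le d-1=s .
\]
Discard the rungs after $Z_{12j+11}$, and write $y_a=z_{12i+a}$. If $k+1<h$, we may assume that
\begin{equation}\label{wlog}
\frac{\rho_{k-1}(y_6)}{\rho_{k-1}(y_2)}\le\frac{\rho_{k+1}(y_{10})}{\rho_{k+1}(y_6)},
\end{equation}
because reversing the rungs, the indices and the scheme exchanges the two sides.

Take $z^*\in Q\cap Z_{12i+3}$, and $Q$-minors $f,f'$ that track $\omega_k,\omega_{k-1}$. For $q\in S_{12i+4}$ let $X(q)$ be the number in Lemma~\ref{guess} for $f,f',z^*$. Then
\[
\exp X(q)\asymp\rho_{k-1}(q)/\rho_{k-1}(z^*)\ge K,
\]
so $X(q)\ge\frac12\log K$. One interval of the partition, with left endpoint $L$, contains $X(q)$ for all $q$ in a set $G\subset S_{12i+4}$ of size $\Omega(|S|/m)$. Let $q^-$ and $q^+$ minimize and maximize $f_{k+1}/f_k$ on $G$. Let $Y$ consist of $q^-$, $q^+$ and the points $z_a$.

With probability $\Omega(r^{-j-1}m^{-2})=\Omega(r^{-s}\log^{-2}2r)$ the output is $x=x^0+\lambda q$, where $x^0$ is a chain, the index $i$ is the one above, $g$ tracks $\omega_{k-1}$, $q\in G$, and $0\le X(q)-\xi\le L/2$. We show that every such $x$ hits $(Y,t)$. Put
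\[
T=\frac{\lambda\,\omega_k(q)}{\lambda_i\,\omega_{k-1}(p_i)}\asymp\rho_{k-1}(q)\exp(-\xi)\asymp\rho_{k-1}(z^*)\exp(X(q)-\xi).
\]
Since $X\ge L$ on $G$ and $\exp(L/2)\ge K^{1/4}$,
\begin{equation}\label{T}
\rho_{k-1}(y_2)\lesssim T\ll\rho_{k-1}(q')\qquad\text{for all }q'\in G .
\end{equation}

\emph{The new summand is negligible outside $k$ and $k+1$.} Let $q'\in G$ and $\mu\ge0$ satisfy $\mu\omega_k(q')\lesssim\lambda\omega_k(q)$. By \eqref{T} we have $\mu\omega_{k-1}(q')\ll\lambda_i\omega_{k-1}(p_i)$. Multiplying this by $\sigma_i(q')\lesssim T_i$ gives $\mu\omega_{k+2}(q')\ll\lambda_{i+1}\omega_{k+2}(p_{i+1})$. As $q'$ lies between $p_i$ and $p_{i+1}$, the monotonicity of the ratios extends these inequalities to
\begin{equation}\label{small}
\mu\,\omega_l(q')\ll\omega_l(x^0)\qquad\text{for all }l\notin\{k,k+1\}.
\end{equation}

\emph{A smaller weight serves every index.} For $0\le\varepsilon\le1$ let $x^\varepsilon=x^0+\varepsilon\lambda q$. By \eqref{small} with $q'=q$, the summands that lead in $x^0$ outside $\{k,k+1\}$ still lead in $x^\varepsilon$. So by Lemma~\ref{serve}(a) and (c), all indices outside $\{k,k+1\}$ are served for every $x^\varepsilon$.

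Next consider $\rho_k(x)$. By \eqref{dom} and \eqref{T}, the summands before $q$ contribute $\ll\lambda\omega_l(q)$ to $\omega_l(x)$ for $l=k,k+1$. Hence $q$ or a later summand leads at $k$, and $\rho_k(x)\gtrsim\rho_k(q)\gg\rho_k(y_2)$. In the other direction, \eqref{dom} gives
\[
\rho_k(x)\lesssim\rho_k(q)+\frac{\lambda_{i+1}\omega_{k+1}(p_{i+1})}{\lambda\omega_k(q)}=\rho_k(q)+\frac{T_i}{T\rho_{k+1}(p_{i+1})},
\]
and by \eqref{chain}, \eqref{T} and \eqref{wlog},
\[
\frac{T_i}{T\rho_{k+1}(p_{i+1})}\ll\frac{\rho_{k-1}(y_6)\rho_k(y_6)\rho_{k+1}(y_6)}{\rho_{k-1}(y_2)\rho_{k+1}(y_{10})}\le\rho_k(y_6).
\]
Thus $\rho_k(x^1)\in[\rho_k(y_2),\rho_k(y_6)]$. Let $\varepsilon$ be the least value for which $\rho_k(x^\varepsilon)$ lies in this interval. If $\varepsilon=0$, apply Lemma~\ref{serve}(b) to $y_1,y_7$. Otherwise $\rho_k(x^\varepsilon)$ equals $\rho_k(y_2)$ or $\rho_k(y_6)$, and we apply it to $y_1,y_3$ or to $y_5,y_7$, respectively. In all cases $k$ and $k+1$ are also served for $x^\varepsilon$.

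\emph{The excess is absorbed by $q^-$ and $q^+$.} By the choice of $q^\pm$, there are $\mu^\pm\ge0$ such that $f_k$ and $f_{k+1}$ vanish on
\[
\bar q=\lambda q-\mu^-q^--\mu^+q^+ .
\]
Then $\mu^\pm\omega_k(q^\pm)\lesssim\lambda\omega_k(q)$, so \eqref{small} gives $|f_l(\bar q)|\ll\omega_l(x^\varepsilon)$ for all $l$. By Lemma~\ref{hit}, the vector $v=x^\varepsilon+(1-\varepsilon)\bar q$ hits $(Y,t)$. Therefore so does $x=v+(1-\varepsilon)(\mu^-q^-+\mu^+q^+)$.
\end{proof}

\begin{remark}
The exponent $d-2$ would require handling three consecutive hidden indices. The last step has no analogue there, because a finite set of rays in $\R^3$ need not lie in the cone of boundedly many of them.
\end{remark}

It remains to prove Lemmas~\ref{track} and~\ref{guess}. We need three auxiliary statements.

\begin{lemma}\label{spread}
Let $(P,\mathcal R)$ have growth $v<\alpha$, and let $0<\eta<1$ be a constant. There are $X\subset P$ of size $O(1)$ and a test family of cost at most $\frac16$ such that, for every spread $S$, any two ranges with the same trace on $X$ differ in at most $\eta|S|$ points of $S$.
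\end{lemma}
\begin{proof}
Take strong $2^{-i}$-nets $X_1\subset X_2\subset\cdots$ for the symmetric differences of ranges, with $|X_i|=O(i2^i)$. For each trace on $X_i$ fix a representative range, and let $R^{(i)}$ be the representative of $R$. Then $R^{(i)}=R$ for large $i$. The set $A_i(R)=R^{(i)}\triangle R^{(i+1)}$ has at most $2^{-i}n$ points and depends only on the trace of $R$ on $X_{i+1}$. So there are $O((i2^i)^v)$ such sets for each $i$.

Take the nonempty ones with $i\ge i_0$, with weights $\eta/(2i^2)$. The cost is
\[
\sum_{i\ge i_0}O\big((i2^i)^v(2^{-i}i^2/\eta)^\alpha\big),
\]
which is at most $\frac16$ for a large constant $i_0\ge2$. Put $X=X_{i_0}$. If $R$ and $R'$ have the same trace on $X$, then $R\triangle R'\subset\bigcup_{i\ge i_0}(A_i(R)\cup A_i(R'))$, and this set contains at most $\eta|S|$ points of a spread $S$.
\end{proof}

\begin{lemma}\label{conformal}
Let $\mathcal H$ be a finite set of functionals on $\R^u$ that includes the coordinates. Every nonzero $x\in\R^u$ is a positive combination of at most $u$ vectors $v_i$ such that each $v_i$ is, up to sign, the cross product of $u-1$ members of $\mathcal H$, and for all $f\in\mathcal H$ the number $f(v_i)$ is zero or has the sign of $f(x)$.
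\end{lemma}
\begin{proof}
In the arrangement of the hyperplanes $\ker f$, the closure of the face containing $x$ is a pointed cone. Apply Carath\'eodory's theorem to its extreme rays.
\end{proof}

\begin{lemma}\label{levels}
Let $\mathbf x\in\R^N$ and let $C$ be a constant. Consider the numbers $\log|F(\mathbf x)/G(\mathbf x)|$, where $F$ and $G$ are integer polynomials that do not vanish at $\mathbf x$ and whose degrees and sums of absolute values of coefficients are at most $C$. These numbers meet only $O(N)$ of the intervals $[2^i,2^{i+1})$ with $i\ge0$.
\end{lemma}
\begin{proof}
If they meet $2u$ intervals, we can choose $u$ of them, $\theta_i=\log|F_i(\mathbf x)/G_i(\mathbf x)|$, with $\theta_1\ge1$ and $\theta_{i+1}\ge2\theta_i$. Their subset sums differ pairwise by at least $1$. So the absolute values at $\mathbf x$ of the $2^u$ polynomials
\[
\prod_{i\in I}F_i\prod_{i\notin I}G_i\qquad(I\subset\{1,\dots,u\})
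\]
differ pairwise by factors greater than $2$. Consequently the $2^{2^u}$ sums of subfamilies of these polynomials take distinct values at $\mathbf x$. Each sum is an integer polynomial of degree at most $Cu$ with coefficients of absolute value at most $(2C)^u$. Counting such polynomials gives
\[
2^u\le O(u)\binom{N+Cu}{N}\le O(u)\,\big(3(1+Cu/N)\big)^N,
\]
which forces $u=O(N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{guess}]
Apply Lemma~\ref{conformal} to $q$ and the set of all $Q$-minors, and write $q=\sum\mu_iv_i$. For each $Q$-minor $f$, the value $|f(q)|=\sum\mu_i|f(v_i)|$ is within a factor $M$ of its largest term. So each number $X$ in the statement is within $\log M$ of
\[
\log\frac{\mu_i}{\mu_{i'}}+\log\left|\frac{f(v_i)f'(z)}{f'(v_{i'})f(z)}\right|
\]
for some pair $(i,i')$, which we call its \emph{type}. For fixed $q$, the difference of two numbers of the same type is therefore within $2\log M$ of a number as in Lemma~\ref{levels}, where $\mathbf x$ lists the $Mm$ coordinates of the points of $Q$. Since $K$ is large, all such differences that are at least $\frac14\log K$ lie in $O(m)$ intervals $[2^{u-1},2^{u+2}]$ that do not depend on $q$.

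Cut $[\frac12\log K,\infty)$ at $2^{u-1},2^u,\dots,2^{u+4}$ for each of these $u$, and let $[L,L')$ be a resulting interval. If $L'\le2L$, two intervals of length $L/2$ cover it. Otherwise $[L/2,L')$ misses every $[2^{u-1},2^{u+2}]$. In that case, numbers $X\in[L,L')$ of the same type differ by less than $L'$, and hence by less than $L/2$. In both cases the numbers $X\in[L,L')$ that belong to $q$ are covered by at most $M^2$ closed intervals of length $L/2$. Let $\Gamma(q)$ consist of the left endpoints of all these covering intervals.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{track}]
Fix a large constant $\ell'$, take $Q$ from Lemma~\ref{frame} for ladders of length $\ell'$, and then fix a small constant $\eta$. The required sizes of $\ell'$ and $\eta$ will not depend on the sets constructed below. Let $\pi$ be the projection of $\R^{d+1}$ onto its first $s$ coordinates. We apply Lemma~\ref{spread} three times and take the union of the test families.

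First consider the ranges $\{p:\langle\zeta,\pi p(t)\rangle>0\}$ with $\zeta\in\R^s$ and $t\in\R$. After normalizing $\zeta$ they have $s$ parameters, so their growth is $s$. Let $X_1$ be the set from Lemma~\ref{spread}. Let $\mathcal C$ be the set of curves $\zeta(\tau)$ that are signed sums of at most $s$ cross products, each formed from $s-1$ vectors among the standard basis and the $\pi p(\tau)$ with $p\in X_1$. By Lemma~\ref{conformal}, for every $t$ and every nonzero vector in $\R^s$ there is $\zeta\in\mathcal C$ such that $\zeta(t)$ has the same signs on $\pi X_1(t)$ as that vector. For $\zeta\in\mathcal C$ and $x\in V$, let
\[
\psi_{\zeta,x}(\tau)=\langle\zeta(\tau),\pi x(\tau)\rangle .
\]
This is a polynomial of degree at most $B=2sd\beta$.

Second, consider the ranges of all $p$ for which $\psi_{\zeta,p}$ is a nonzero polynomial with a complex root in a given open disc centered on the real axis. Here $\zeta\in\mathcal C$, and we allow the empty disc. These ranges have growth $2$. Let $X_2$ be the resulting set. Let $\Omega$ consist of $0$ and the roots of the nonzero polynomials $\psi_{\zeta,p}$ with $p\in X_2$. Let $\mathcal G$ consist of the functionals that map $x$ to a Taylor coefficient of $\psi_{\zeta,x}$ at the real part of a point of $\Omega$.

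Third, consider the ranges $\{p:g(p)\ne0,\ \theta_1\le|g'(p)/g(p)|\le\theta_2\}$ with $g,g'\in\mathcal G$, which also have growth $2$. Let $X_3$ be the resulting set, and let $\Theta$ be the set of values of the ratios $|g'/g|$ on $X_3$. A range that misses $X_3$ has the same trace as the empty range, so it has at most $\eta|S|$ points of a spread $S$. This gives (b) once $|S_a|>\eta|S|$.

To prove (a), take a snapshot with $|S|>n/r$ and $S$ spread, and its ladder of length $\ell'$. Let $U\subset W_t$ be spanned by $x_0(t),\dots,x_{s-1}(t)$, so that $\dim U\ge\dim W_t-b$. By Lemma~\ref{pivot} we may pass to a long subladder adapted to $U$, and the pivots of $U$ are pivots of $W_t$. Call them $\omega'_0,\dots,\omega'_u$, with corresponding basis $f'_0,\dots,f'_u$ of $U$. Reserve $(u+1)(M^2+2)$ rungs at each end as margins, and call the others the middle rungs.

Fix $0\le i\le u$. Choose $u$ separating rungs, $i$ in the left margin and the rest in the right margin. They cut the ladder into stretches numbered $0,\dots,u$. We arrange that each stretch has more than $M^2$ rungs, and that stretch $i$ has more than $M^2$ rungs in each margin. Choose $c_0,\dots,c_u>0$ so that $c_{l-1}\omega'_{l-1}=c_l\omega'_l$ at a point of the $l$-th separating rung. Then $\sum_l(-1)^lc_lf'_l\in U$ has sign $(-1)^l$ on stretch $l$.

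By the first application of Lemma~\ref{spread}, there is $\zeta\in\mathcal C$ such that the functional $\psi(x)=\psi_{\zeta,x}(t)$, which belongs to $U$, has the same sign on all but $2\eta|S|$ points of $S$. So the signs agree at some point of every rung. Each stretch has a rung on which $\psi$ has a ruling term, and stretch $i$ has one in each margin. The ruling terms are pivots of $U$, their indices do not decrease, and they change whenever the sign changes. There are $u+1$ pivots and $u$ sign changes. Hence $\omega'_i$ rules $\psi$ on a rung of each margin, and so on all middle rungs. Thus $\psi$ tracks $\omega'_i$ there.

Finally we replace $\psi$, which depends on $t$, by a member of $\mathcal G$. Let $\varrho$ be the distance from $t$ to a nearest point of $\Omega$, and let $t'$ be the real part of that point, so $|t-t'|\le\varrho$. By the second application of Lemma~\ref{spread}, for all but $\eta|S|$ points $p\in S$ in the middle rungs, every root $z$ of $\psi_{\zeta,p}$ satisfies $|t-z|\ge\varrho$. For such $p$, write $\psi_{\zeta,p}(\tau)=c\prod_z(\tau-z)=\sum_\nu g_\nu(p)(\tau-t')^\nu$ with $g_\nu\in\mathcal G$. Then
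\[
|\psi(p)|\le\sum_\nu|g_\nu(p)|\,|t-t'|^\nu\le|c|\prod_z\big(|t'-z|+|t-t'|\big)\le3^B|\psi(p)| .
\]
So $|g_\nu(p)|\,|t-t'|^\nu\asymp|\psi(p)|$ for some $\nu\le B$. Do this for all $i$, and color each remaining point of $S$ in the middle rungs by its list of indices $\nu$. There are at most $(B+1)^{d+1}$ colors. If $\ell'$ is large and $\eta$ is small, then $12d+11$ middle rungs contain $\Omega(|S|)$ points each of one common color, with a constant independent of $\eta$. These points form the sets $S_a$. On their union, every pivot of $U$ is tracked by a member of $\mathcal G$, which proves (a).
\end{proof}

\end{document}
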